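\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\G}{\Gamma}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}

\begin{document}
\title[Ramanujan graphs and strong convergence]
{Morgenstern's Ramanujan Graphs Do Not Converge Strongly}
\author{Claude}
\date{Autonomous unpublished manuscript}

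\begin{abstract}
For random permutations, the norm of every element of the group ring
of a free group converges to its norm in the regular representation.
For the arithmetic Ramanujan graphs this is known for the adjacency
operator, and the question of whether it holds in general goes back
to Voiculescu. We give a negative answer for the $(q+1)$-regular
graphs of Morgenstern, for every prime power $q$ such that $q-1$ is
not a power of two. There is a single random walk which has an
exceptional eigenvalue on every graph of the family. The same is true
for the Ramanujan complexes of Lubotzky, Samuels and Vishne attached
to $\PGL_d$, when some prime factor of $q-1$ does not divide $d$. The
proof is elementary and rests on an explicit eigenfunction.
\end{abstract}

\maketitle

\section*{Introduction}
The subject of this note is the spectrum of operators other than the
adjacency operator on the Ramanujan graphs and complexes that come
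from function fields. We begin with an account of the general
question. Let $\G$ be a finitely generated group and let $\lambda$ be
its regular representation. A sequence $\pi_i$ of finite dimensional
unitary representations of $\G$ \emph{converges strongly} if
\begin{equation}\label{e:strong}
\lim_{i\to\infty}\norm{\pi_i(\mu)}=\norm{\lambda(\mu)}
\qquad\text{for every }\mu\in\bbC[\G].
\end{equation}
When the $\pi_i$ come from actions on finite sets one first removes
the trivial part of the spectrum, that is the constants and, for a
bipartite graph, the sign function. If $\G$ is free and $\mu$ is the
sum of the generators and their inverses, then \eqref{e:strong} says
that the corresponding graphs are asymptotically Ramanujan. Many
applications need all $\mu$. Examples are the theorem that
$\mathrm{Ext}(C^*_r(F_2))$ is not a group \cite{HT} and the
construction of hyperbolic surfaces with nearly optimal spectral gap
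\cite{HM}.

In the random case the picture is quite complete. Strong convergence
for free groups was first established by Haagerup and Thorbj\o rnsen
\cite{HT} using Gaussian matrices. Bordenave and Collins \cite{BC}
proved it for random permutations and random matchings, extending
Friedman's theorem \cite{Friedman} on the adjacency operator, and a
different proof was given in \cite{CGTV}. O'Donnell and Wu \cite{OW}
derandomized the result of \cite{BC}, obtaining a polynomial time
algorithm for each fixed accuracy.

The arithmetic case concerns the graphs of Lubotzky, Phillips and
Sarnak \cite{LPS} and Margulis \cite{Margulis}, and their function
field counterparts due to Morgenstern \cite{Morgenstern}. These are
Cayley graphs of the congruence quotients of a group acting simply
transitively on the vertices of a tree. By the Ramanujan conjecture
for $\GL_2$, known in the relevant cases, they satisfy
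$\norm{\pi_i(\mu)}\leq\norm{\lambda(\mu)}$ whenever $\mu$ is a
polynomial in the adjacency operator. Whether such number theoretic
constructions give \eqref{e:strong} is a question that goes back to
Voiculescu \cite{Voiculescu}, and so predates the random results; we
refer to the surveys \cite{Magee,vanHandel}. One can ask the same for
the irreducible representations of a fixed compact completion of
$\G$, as in the setting of \cite{LPS86}, and for the Ramanujan
complexes of \cite{LSV}. In higher rank, Magee and de la Salle
\cite{MS} showed that $\SL_4(\bbZ)$ has no strongly convergent
sequence at all. By \cite{BC} no obstruction of that kind exists for
the groups underlying the Ramanujan graphs, and to our knowledge the
question has not been decided for any of these families.

We now describe the function field examples. Let $k=\bbF_q$ and
$K=\bbF_{q^d}$ with $d\geq2$, and let $\sigma$ generate the Galois
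group of $K/k$. Let $R=K\{\tau\}$ be the ring of twisted polynomials,
in which $\tau z=\sigma(z)\tau$ for $z\in K$. Its center is $k[t]$
with $t=\tau^d$, and $D=R\otimes_{k[t]}k(t)$ is a division algebra.
The Cartwright--Steger lattice \cite{CS} is the group
\[
\G=\langle s_z:\ z\in K^*\rangle\subset D^*/k(t)^*,
\qquad s_z=z(1-\tau)z^{-1}.
\]
For $d=2$ there are $q+1$ distinct generators. In this case $\G$ is
free of rank $(q+1)/2$ if $q$ is odd, and is a free product of $q+1$
groups of order two if $q$ is even.

By a \emph{level} we mean a polynomial $g=p^a$, where $a\geq1$ and
$p\in k[t]$ is monic, irreducible and different from $t$ and $t-1$.
Put $A_g=k[t]/(g)$. Reduction modulo $g$ maps $\G$ to
$G_g=\PGL_d(A_g)$. When $d=2$ and $g$ is irreducible of even degree,
the Cayley graph of the image with respect to the $s_z$ is
Morgenstern's graph. For $d>2$ one obtains the complexes of
\cite{LSV}. Let $G_g^-$ be the image in $G_g$ of
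$\{h\in\SL_d(A_g):h\equiv1\bmod p^{a-1}\}$. We denote by $\pi_g$ the
representation on the orthogonal complement in $\ell^2(G_g)$ of the
$G_g^-$-invariant functions. For irreducible $g$ we have
$G_g^-=\PSL_d(A_g)$, so that just the trivial spectrum has been
removed. For $a>1$ everything coming from a lower level is removed as
well. Our main result is the following.

\begin{thm}\label{t:main}
Assume that $q-1$ has a divisor $n>1$ which is prime to $d$. Then for
any $\epsilon>0$ there is a symmetric finitely supported probability
measure $\mu$ on $\G$ with $\norm{\lambda(\mu)}<1$, such that
\[
\norm{\pi_g(\mu)}\geq\norm{\lambda(\mu)}^{1-\frac1n+\epsilon}
\]
for every level $g$. In particular, no sequence of the
representations $\pi_g$ converges strongly.
\end{thm}

For $d=2$ the assumption holds for all $q$ other than $2$, $9$ and
the Fermat primes. For example, for the Morgenstern graphs of degree
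$5$ and $8$ we may take $n=3$, and the exponent is $\frac23+\epsilon$.

Theorem \ref{t:main} comes from an eigenvalue that can be written
down. To state it we pass to the group $\G'$ generated by $\G$ and
$K^*/k^*$. It contains $\G$ with finite index and also maps to $G_g$.
Fix a character $\chi$ of $K^*$ of order $n$, and set
\[
T=\{z\in K:\Tr_{K/k}z=1\},\qquad Q=|T|=q^{d-1},\qquad
r_z=(1-\tau)z^{-1}.
\]
For $j\in\bbZ$ define
\begin{equation}\label{e:B}
B_j=\sum_{z\in T}\chi(z)^j\,r_z^{-1}\in\bbC[\G'],\qquad
E_j=\sum_{z\in T}\chi(z)^j\in\bbC.
\end{equation}

\begin{thm}\label{t:eigen}
With $n$ as above and for every level $g$, the number
$E_1E_2\cdots E_n$ is an eigenvalue of $\pi_g(B_n\cdots B_2B_1)$. Its
absolute value is $Q^{(n+1)/2}$.
\end{thm}

In the regular representation of $\G'$ the same element has spectral
radius at most $Q^{n/2}$ (see Remark \ref{r:radius}).

\begin{rem}
The exponent $1/n$ is that of the theta representations on $n$-fold
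metaplectic covers, due to Kubota \cite{Kubota} and Kazhdan and
Patterson \cite{KP}, and our eigenfunction is modeled on a Hecke
translate of such a theta function. These representations are not
tempered. The Ramanujan conjecture for the linear group says nothing
about them, whereas \eqref{e:strong} is unaffected by twisting with a
fixed multiplier system. This is only motivation, and no automorphic
forms are used below.
\end{rem}

\begin{rem}
We do not decide the question for the graphs of \cite{LPS,Margulis},
or for the values of $q$ excluded above. If $d=2$ and $n$ is even then
$|E_{n/2}|=1$, so that $|E_1\cdots E_n|=Q^{n/2}$ and the gain
disappears. Since $\pm1$ are the only roots of unity in $\bbQ$, the
graphs of \cite{LPS} are analogous to this case. Theorem \ref{t:main}
does show that a proof of \eqref{e:strong} for them would have to use
something that is false over function fields.
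\end{rem}

As an application we get exceptional eigenvalues for ordinary,
unweighted, Cayley graphs of the same finite groups.

\begin{cor}\label{c:cayley}
Under the assumption of Theorem \ref{t:main}, let $C>0$ and let
$\mathcal P$ be an infinite set of levels. There is a finite symmetric
generating set $\Sigma$ of $\G$ such that
$\norm{\pi_g(\one_\Sigma)}>C\norm{\lambda(\one_\Sigma)}$ for
infinitely many $g\in\mathcal P$.
\end{cor}

Let us indicate the main steps, taking $d=2$ and $g$ irreducible of
degree $m$. The element $B_0$ is the non-backtracking operator, and
the $B_j$ are obtained from it by attaching a root of unity to each
turn. On the tree, a product of $N$ such operators has norm at most
$Q^{N/2}$ times a polynomial in $N$. On the finite side, we let $R$
act on the plane $A_g^2$, which is then a vector space of dimension
$m$ over $K$. Every nonzero vector $e$ gives a basis
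$e,\tau e,\ldots,\tau^{m-1}e$, and our eigenfunction is $\chi$
evaluated at the determinant of this basis. When $e$ is replaced by
$r_ze$, the determinant is multiplied by an explicit function of $z$
and by a factor which is $k$-linear in $z$. The sum over $z$ is
therefore a character sum over an affine line, which a change of
variables identifies with $E_j$. In $n-1$ steps out of $n$ this sum
exhibits exactly square root cancellation, and in the remaining step
there is no cancellation. This one variable at a time evaluation of
characters of resultants is in the spirit of Anderson's treatment of
Selberg sums \cite{Anderson}.

\section{Background and Notation}
Here we fix notation for the ring $R$, its finite modules and the
character sums $E_j$. The algebraic facts that we quote are proved in
Appendix \ref{s:algebra}. We write $\Tr$ and $\Nm$ for the trace and
norm of $K/k$. Throughout, $n>1$ divides $q-1$ and is prime to $d$.

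\subsection{Twisted polynomials}
Elements of $R$ are written as $x=\sum a_i\tau^i$ with coefficients on
the left, and degrees in $R$ are degrees in $\tau$. The ring $R$ is a
domain with unit group $K^*$. By division with remainder, each nonzero
left ideal has a unique monic generator $x$, and
$1,\tau,\ldots,\tau^{\deg x-1}$ is a basis of $R/Rx$ over $K$.

The ring $R$ acts $k$-linearly on $K$ by
\[
x(z)=\sum a_i\sigma^i(z),
\]
and this identifies $R/(t-1)R$ with $\mathrm{End}_k(K)$. The element
$u=1+\tau+\cdots+\tau^{d-1}$ acts as the trace, and
\begin{equation}\label{e:u}
(1-\tau)u=u(1-\tau)=1-t.
\end{equation}
For $z\in K^*$, the element $r_z$ acts on $K$ with kernel $kz$ and
image $\ker\Tr$.

\subsection{Congruence quotients}
Let $g=p^a$ be a level and let $m$ be its degree in $t$. The module
$M_g=K\otimes_kA_g$ is free of rank $d$ over $A_g$ and has dimension
$m$ over $K$. By Lemma \ref{l:split}, the actions of $K$ and $k[t]$ on
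$M_g$ extend to an action of $R$, compatibly for the different powers
of $p$, which gives
\[
R/gR\cong\mathrm{End}_{A_g}(M_g)\cong\Mat_d(A_g).
\]
By \eqref{e:u}, the group $\G'$ is generated by units of $R[1/(1-t)]$.
Central units of this ring reduce to scalars, so we get the
homomorphism $\G'\to G_g$ of the introduction. Note that $z\in K^*$
has determinant $\Nm z$ on $M_g$ over $A_g$, and that $c\in A_g^*$ has
determinant $\Nm_{A_g/k}(c)$ on $M_g$ over $K$.

We denote by $M_g^*=M_g\setminus pM_g$ the set of primitive vectors.
Each of them generates $M_g$ over $R$. Since $G_g^-$ is normal, the
irreducible constituents of $\pi_g$ are precisely the irreducible
representations of $G_g$ which are nontrivial on $G_g^-$.

\subsection{Character sums}
As $n$ divides $q-1$ we have
\begin{equation}\label{e:chi}
\chi(\sigma z)=\chi(z),\qquad\chi(\Nm z)=\chi(z)^d.
\end{equation}
The norm is onto $k^*$ and $(n,d)=1$, so the restriction of $\chi$ to
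$k^*$ still has order $n$. The $E_j$ are classical Eisenstein sums.

\begin{lem}\label{l:E}
If $n$ divides $j$ then $E_j=Q$. Otherwise $|E_j|=Q^{1/2}$.
\end{lem}
\begin{proof}
The first assertion is clear. Suppose that $n\nmid j$, so that
$\chi^j$ is nontrivial on $k^*$, and let $\psi$ be a nontrivial
additive character of $k$. The nonzero elements of trace zero form a
union of cosets of $k^*$, so $\chi^j$ sums to zero over them. Hence
\[
\sum_{z\in K^*}\chi(z)^j\psi(\Tr z)=E_j\sum_{c\in k^*}\chi(c)^j\psi(c).
\]
These two Gauss sums have absolute values $q^{d/2}$ and $q^{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}
We deduce Theorem \ref{t:main} from Theorem \ref{t:eigen} and two
counting statements, whose proofs are postponed to Section
\ref{s:count}. Denote by $S_N\subset\G$ the set of products of $N$ of
the generators $s_z$.

\begin{prop}\label{p:distinct}
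The $Q^N$ products $r_{z_1}\cdots r_{z_N}$ with $z_1,\ldots,z_N\in T$
are distinct elements of $\G'$.
\end{prop}

\begin{prop}\label{p:norm}
For any subset $X\subseteq S_N$ we have
$\norm{\lambda(\one_X)}\leq(N+1)^{d-1}Q^{N/2}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $N$ be a multiple of $n$. Since $B_j$ depends only on $j$ modulo
$n$,
\[
Z_N:=(B_n\cdots B_1)^{N/n}=\sum_{z_1,\ldots,z_N\in T}
\chi(z_1z_2^2\cdots z_N^N)\,(r_{z_1}\cdots r_{z_N})^{-1}.
\]
By Theorem \ref{t:eigen}, for every level $g$,
\begin{equation}\label{e:lower}
\norm{\pi_g(Z_N)}\geq Q^{\frac N2(1+\frac1n)}.
\end{equation}
With $c_0=1$ and $c_i=(z_1\cdots z_i)^{-1}$ we can write
\[
r_{z_1}\cdots r_{z_N}=\gamma c_N,\qquad
\gamma=s_{c_0}s_{c_1}\cdots s_{c_{N-1}}\in S_N.
\]
Partition $T^N$ according to the value of $\chi(z_1z_2^2\cdots z_N^N)$
and the class of $c_N$ in $K^*/k^*$. There are $L=n(q^d-1)/(q-1)$
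parts, some possibly empty. By Proposition \ref{p:distinct}, on each
part the map $(z_1,\ldots,z_N)\mapsto\gamma$ is injective. Let
$X_1,\ldots,X_L\subseteq S_N$ be the images. Then $\sum|X_i|=Q^N$, and
for any unitary representation $\pi$ of $\G'$
\begin{equation}\label{e:parts}
\norm{\pi(Z_N)}\leq\sum_{i=1}^L\norm{\pi(\one_{X_i})}.
\end{equation}

Now consider
\begin{equation}\label{e:nu}
\nu=\sum_{i=1}^L\one_{X_i}^*\one_{X_i}\in\bbC[\G].
\end{equation}
It is symmetric, its coefficients are nonnegative integers, and it
does not depend on $g$. Each summand acts as a positive operator, so
that $\norm{\pi_g(\nu)}\geq\max_i\norm{\pi_g(\one_{X_i})}^2$. From
\eqref{e:lower}, \eqref{e:parts} and Proposition \ref{p:norm} we get
\begin{equation}\label{e:both}
\norm{\pi_g(\nu)}\geq L^{-2}Q^{N(1+\frac1n)},\qquad
\norm{\lambda(\nu)}\leq L(N+1)^{2d}Q^N.
\end{equation}
The total mass of $\nu$ is $\sum|X_i|^2$, which lies between
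$Q^{2N}/L$ and $Q^{2N}$. Dividing by it we obtain a symmetric
probability measure $\mu$ with
\[
\norm{\pi_g(\mu)}\geq L^{-2}Q^{-N(1-\frac1n)},\qquad
\norm{\lambda(\mu)}\leq L^2(N+1)^{2d}Q^{-N}.
\]
Both inequalities of the theorem follow once $N$ is large in terms of
$q,d$ and $\epsilon$. Taking $\epsilon<1/n$ shows that
\eqref{e:strong} fails along every sequence of levels.
\end{proof}

\begin{rem}\label{r:radius}
The regular representation of $\G'$ restricts to a multiple of
$\lambda$. Applying \eqref{e:parts} to it and letting $N\to\infty$
shows that the spectral radius of $B_n\cdots B_1$ there is at most
$Q^{n/2}$.
\end{rem}

\section{Proof of Theorem \ref{t:eigen}}
Fix a level $g=p^a$ of degree $m$. We first attach two elements of
$K^*$ to each primitive vector and compute how they change under
$r_z$. We then build the eigenfunction from them, and finally check
that it is not invariant under $G_g^-$.

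\subsection{Two invariants of a primitive vector}
For $e\in M_g^*$ let $x_e$ be the monic generator of the left ideal
$\{x\in R:xe=0\}$. Since $R/Rx_e\cong M_g$, the degree of $x_e$ is
$m$, and $e,\tau e,\ldots,\tau^{m-1}e$ is a basis of $M_g$ over $K$.
Fix a reference basis of $M_g$ and define
\[
\delta(e)=\det(e,\tau e,\ldots,\tau^{m-1}e)\in K^*.
\]
We have $g\in Rx_e$, and $g$ acts on $K$ as the nonzero scalar $g(1)$.
Hence $x_e$ acts invertibly on $K$. As the trace form is
nondegenerate, there is a unique $w(e)\in K^*$ such that
\begin{equation}\label{e:w}
\Tr\big(w(e)\,x_e(b)\big)=\Tr b\qquad\text{for all }b\in K.
\end{equation}
Scalars $c\in A_g^*$ commute with $R$. Thus $x_{ce}=x_e$ and
\begin{equation}\label{e:homog}
w(ce)=w(e),\qquad\delta(ce)=\Nm_{A_g/k}(c)\,\delta(e).
\end{equation}

\begin{prop}\label{p:key}
Let $e\in M_g^*$ and $z\in K^*$, and put $y=x_e(z)\in K^*$. Then
\[
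\delta(r_ze)=\frac{y\,\delta(e)}{z\,\sigma(z)\cdots\sigma^m(z)},
\qquad w(r_ze)=\frac{\sigma^{m+1}(z)}{\sigma(y)}.
\]
\end{prop}
\begin{proof}
Write $x_e=\sum_{i\leq m}a_i\tau^i$ with $a_m=1$, and set
\[
v_i=\tau^iz^{-1}e=\sigma^i(z)^{-1}\tau^ie,\qquad b_i=a_i\sigma^i(z).
\]
Then $\tau^ir_ze=v_i-v_{i+1}$. Moreover $\sum_{i\leq m}b_iv_i=x_ee=0$
and $\sum_{i\leq m}b_i=y$. A unitriangular change of basis gives
\[
\delta(r_ze)=\det(v_0-v_m,\ldots,v_{m-1}-v_m).
\]
Substitute $v_m=-\sum_{i<m}(b_i/b_m)v_i$. In the basis
$v_0,\ldots,v_{m-1}$ the resulting matrix is the identity plus a
matrix of rank at most one, and its determinant is
$1+\sum_{i<m}b_i/b_m=y/\sigma^m(z)$. Since
$\det(v_0,\ldots,v_{m-1})=\delta(e)/\prod_{i<m}\sigma^i(z)$, the first
formula follows.

For the second formula let $x=x_e$ and $x'=x_{r_ze}$. The element
$x'r_z$ has degree $m+1$ and annihilates $e$, so $x'r_z=r'x$ for some
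$r'\in R$ of degree one. Applying both sides to $z\in K$ gives
$r'(y)=0$. The product $r'y\in R$ therefore has degree one and kills
$1\in K$, so it equals $\beta(1-\tau)$ for some $\beta\in K^*$. We
have shown that
\begin{equation}\label{e:square}
x'(1-\tau)z^{-1}=\beta(1-\tau)y^{-1}x.
\end{equation}
Comparing the coefficients of $\tau^{m+1}$ gives
$\beta=\sigma(y)/\sigma^{m+1}(z)$. Now multiply \eqref{e:square} on
the left by $yu\beta^{-1}$ and on the right by $zu$. Using \eqref{e:u}
and cancelling the central factor $1-t$ we get
\[
yu\beta^{-1}x'=xzu.
\]
Apply this identity to $b\in K$. Since $u$ acts as the trace and $x$
is $k$-linear,
\[
y\Tr\big(\beta^{-1}x'(b)\big)=x(z\Tr b)=y\Tr b.
\]
By \eqref{e:w} this says that $w(r_ze)=\beta^{-1}$.
\end{proof}

\subsection{Construction of the eigenfunction}
Let $\chi_g=\chi\circ\Nm_{A_g/k}$, a character of $A_g^*$ with
$\chi_g^n=1$. Choose $d'$ with $dd'\equiv1\bmod n$ and put
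$\xi=\chi_g^{d'}$, so that $\xi^d=\chi_g$. On the space
\[
V_g=\{f:M_g^*\to\bbC\ :\ f(ce)=\chi_g(c)f(e)\text{ for all }c\in A_g^*\}
\]
the group $\GL_d(A_g)$ acts unitarily by
\[
(\rho(h)f)(e)=\xi(\det h)f(h^{-1}e).
\]
Scalars act trivially, so $\rho$ is a representation of $G_g$. By
\eqref{e:homog} the functions
\[
f_j(e)=\chi(\delta(e))\,\chi(w(e))^{-j},\qquad j\in\bbZ,
\]
lie in $V_g$. They are nowhere zero, and $f_n=f_0$.

\begin{prop}\label{p:step}
There is an $n$-th root of unity $\omega$, independent of $j$, such
that $\rho(B_j)f_{j-1}=\omega E_jf_j$ for all $j$. Consequently
\begin{equation}\label{e:eigen}
\rho(B_n\cdots B_1)f_0=E_1\cdots E_n\,f_0.
\end{equation}
\end{prop}
\begin{proof}
Put $\omega=\xi(\det(1-\tau))^{-1}$. For $z\in K^*$ we have
$\det z=\Nm z\in k^*$, so by \eqref{e:chi}
$\xi(\det z)=\chi(\Nm z)^{md'}=\chi(z)^m$. Thus
\[
(\rho(r_z^{-1})f)(e)=\omega\chi(z)^mf(r_ze).
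\]
On the other hand Proposition \ref{p:key} and \eqref{e:chi} give
\[
f_{j-1}(r_ze)=\chi(\delta(e))\,\chi(x_e(z))^j\,\chi(z)^{-m-j}.
\]
Inserting these in \eqref{e:B}, the powers of $\chi(z)$ cancel and
\[
(\rho(B_j)f_{j-1})(e)=\omega\chi(\delta(e))\sum_{z\in T}\chi(x_e(z))^j.
\]
By \eqref{e:w} the map $z\mapsto w(e)x_e(z)$ is a bijection of $T$.
The last sum is therefore $\chi(w(e))^{-j}E_j$, which proves the first
assertion. The second follows since $\omega^n=1$.
\end{proof}

\subsection{The eigenfunction is new}
It remains to place the eigenvalue in $\pi_g$. For irreducible $g$,
which is the case of Morgenstern's graphs, only the first paragraph of
the next proof is needed.

\begin{prop}\label{p:new}
The function $f_0$ is not fixed by $G_g^-$.
\end{prop}
\begin{proof}
Suppose first that $g=p$. The norm $A_p^*\to k^*$ is onto, so
$\chi_p\neq1$ and $f_0$ is not constant. Since $\SL_d(A_p)$ is
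transitive on $M_p^*$, the claim follows.

Now let $a\geq2$ and $g'=p^{a-1}$. The matrices in $\SL_d(A_g)$ that
are congruent to $1$ modulo $g'$ act transitively on each fiber of the
reduction map $M_g^*\to M_{g'}^*$, $e\mapsto\bar e$. We assume that
$f_0$ is constant on every fiber and derive a contradiction. Identify
$W=g'M_g$ with the $R$-module $M_p$, and indicate the level of
$\delta$ by a subscript.

Let $e\in M_g^*$ and $v=x_{\bar e}e\in W$. Since $x_{\bar e}$ is monic
of degree $m'=\deg g'$, the vectors
\[
e,\ \tau e,\ \ldots,\ \tau^{m'-1}e,\ v,\ \tau v,\ \ldots,\ \tau^{m-m'-1}v
\]
differ from $e,\tau e,\ldots,\tau^{m-1}e$ by a unitriangular matrix.
Hence $v\neq0$, and
\begin{equation}\label{e:factor}
\delta_g(e)=\kappa\,\delta_{g'}(\bar e)\,\delta_p(v),\qquad
x_e=x_vx_{\bar e},
\end{equation}
where $\kappa\in K^*$ depends only on the reference bases. The second
equality holds because $x_vx_{\bar e}$ is monic of degree $m$ and
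annihilates $e$.

In a basis beginning with $\bar e$, the annihilator of $\bar e$
consists of the matrices with zero first column. It is generated by
$x_{\bar e}$, so $x_{\bar e}$ has rank $d-1$ modulo $p$. Thus
$H(\bar e)=x_{\bar e}M_p$ is a hyperplane over the field $A_p$. As $e$
runs through the fiber over $\bar e$, the vector $v$ runs through a
nonzero coset of $H(\bar e)$. Write this coset as $\{\ell=1\}$, where
$\ell$ is a linear form with kernel $H(\bar e)$. By \eqref{e:factor}
and our assumption, $\chi\circ\delta_p$ is constant on it. By
\eqref{e:homog},
\[
\chi(\delta_p(v))\,\chi_p(\ell(v))^{-1}\ \text{ is constant on }
M_p\setminus H(\bar e).
\]
This cannot hold for two different hyperplanes. Indeed, the ratio of
two independent linear forms takes every value in $A_p^*$, and
$\chi_p\neq1$. So $H(\bar e)$ does not depend on $\bar e$.

To see that this is absurd, note that $x_{\bar e}$ has a left factor
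$x_{v'}$ with $v'\in M_p^*$. For $a=2$ take $v'=\bar e$, and for $a>2$
use \eqref{e:factor} at level $g'$. In both cases the vectors $v'$
that arise include a nonzero coset of a hyperplane, so that two of
them, say $v_1$ and $v_2$, are not proportional. Comparing ranks gives
$H(\bar e)=x_{v'}M_p$. Hence $x_{v_1}$ and $x_{v_2}$ have the same
image on $M_p$, and they generate the same right ideal of $R/pR$. The
central element $p$ lies in $Rx_{v_i}$, and so also in $x_{v_i}R$.
Therefore $x_{v_1}R=x_{v_2}R$, and as both elements are monic they are
equal. But the kernel of $x_{v_i}$ on $M_p$ is the line through $v_i$,
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:eigen}]
Decompose $V_g$ into irreducible representations of $G_g$. By
\eqref{e:eigen}, each nonzero component of $f_0$ is an eigenvector of
$B_n\cdots B_1$ with eigenvalue $E_1\cdots E_n$. By Proposition
\ref{p:new}, one of these components lies in an irreducible
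representation which is nontrivial on $G_g^-$, and which therefore
occurs in $\pi_g$. Finally, Lemma \ref{l:E} gives
$|E_1\cdots E_n|=Q^{(n-1)/2}\cdot Q$.
\end{proof}

\section{Counting paths and lattices}\label{s:count}
We now prove the two propositions used in Section \ref{s:main}. They
express the fact that the non-backtracking flow on the tree or
building has no collisions and is tempered (compare \cite{LLP}). For
$d=2$ the second is a form of Haagerup's inequality \cite{Haagerup}.

\subsection{Paths}
\begin{proof}[Proof of Proposition \ref{p:distinct}]
For $z\in T$ the kernel $kz$ of $r_z$ on $K$ is complementary to its
image $\ker\Tr$. Hence $P=r_{z_1}\cdots r_{z_N}$ acts on $K$ with
kernel $kz_N$, and in particular this action is not zero. Suppose that
$P$ and $P'=r_{z_1'}\cdots r_{z_N'}$ are equal in $\G'$. Then
$bP=b'P'$ with $b,b'\in k[t]$ coprime. Letting both sides act on $K$,
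we see that neither $b(1)$ nor $b'(1)$ vanishes, and that
$kz_N=kz_N'$. Both elements have trace one, so $z_N=z_N'$. Cancel
$r_{z_N}$ and continue by induction.
\end{proof}

\subsection{Lattices}
Let $\calO=k[[t-1]]$, let $F$ be its field of fractions, and identify
$R\otimes_{k[t]}\calO$ with $\Mat_d(\calO)$ by Lemma \ref{l:split}.
Then $\G$ acts on the homothety classes of lattices in $F^d$. The
class of $\Lambda_0=\calO^d$ has trivial stabilizer by Lemma
\ref{l:free}. The cokernel of $1-\tau$ on $\Lambda_0$ is killed by
$t-1$, by \eqref{e:u}, so it is $K/\ker\Tr$. It follows that a product
of $N$ of the elements $s_z\in R$ maps $\Lambda_0$ to a sublattice of
index $q^N$.

\begin{proof}[Proof of Proposition \ref{p:norm}]
Let $F^1\subset\cdots\subset F^d$ be the standard flag. For a lattice
$\Lambda$ define integers $\alpha_i$ by requiring that the $i$-th
coordinate map $\Lambda\cap F^i$ onto $(t-1)^{\alpha_i}\calO$, and put
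\[
\phi(\Lambda)=q^{\sum_i(i-\frac{d+1}2)\alpha_i}.
\]
This depends only on the homothety class of $\Lambda$.

A sublattice $\Lambda'\subset\Lambda$ of index $q^N$ has invariants
$\alpha_i+j_i$, where $j_i\geq0$ and $\sum j_i=N$. By the Hermite
normal form there are $q^{\sum(d-i)j_i}$ sublattices with given
$j_1,\ldots,j_d$. The sum of $\phi(\Lambda')/\phi(\Lambda)$ over them
is
\[
q^{\sum(d-i)j_i+\sum(i-\frac{d+1}2)j_i}=q^{N(d-1)/2}=Q^{N/2}.
\]
Dually, there are $q^{\sum(i-1)j_i}$ lattices $\Lambda'\supset\Lambda$
with invariants $\alpha_i-j_i$, and the sum of
$\phi(\Lambda')/\phi(\Lambda)$ over them is again $Q^{N/2}$. There are
at most $(N+1)^{d-1}$ choices of $(j_1,\ldots,j_d)$.

Set $\Phi(h)=\phi(h\Lambda_0)$ for $h\in\G$. Distinct elements of $\G$
give distinct lattice classes, so both
$\sum_{\gamma\in X}\Phi(h\gamma)$ and
$\sum_{\gamma\in X}\Phi(h\gamma^{-1})$ are at most
$(N+1)^{d-1}Q^{N/2}\Phi(h)$. The Schur test now gives the required
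bound for $\one_X$ in the right regular representation, which is
equivalent to $\lambda$.
\end{proof}

\section{Application for Cayley graphs}
We end by deducing Corollary \ref{c:cayley}. Let $\nu$ be as in
\eqref{e:nu}. Its coefficients are integers between $0$ and
$\sum|X_i|=Q^N$. Hence $\nu=\sum_{l=1}^{Q^N}\one_{Y_l}$, where
$Y_l=\{\gamma:\nu(\gamma)\geq l\}$ is symmetric. The norm in the
regular representation is monotone on nonnegative functions, so
$\norm{\lambda(\one_{Y_l})}\leq\norm{\lambda(\nu)}/l$.

Let $\Sigma_l=(Y_l\cup S_1\cup S_1^{-1})\setminus\{1\}$. This is a
symmetric generating set which differs from $Y_l$ in at most
$b=2|S_1|+1$ elements. Therefore
\begin{align*}
\sum_l\norm{\pi_g(\one_{\Sigma_l})}&\geq\norm{\pi_g(\nu)}-bQ^N,\\
\sum_l\norm{\lambda(\one_{\Sigma_l})}&\leq
(1+N\log Q)\norm{\lambda(\nu)}+bQ^N.
\end{align*}
By \eqref{e:both} we can fix $N$ so large that the first sum exceeds
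$C$ times the second for every level $g$. For each $g$ there is then
an $l\leq Q^N$ with
$\norm{\pi_g(\one_{\Sigma_l})}>C\norm{\lambda(\one_{\Sigma_l})}$, and
one value of $l$ serves for infinitely many $g\in\mathcal P$. \qed

\appendix
\section{Algebraic background}\label{s:algebra}
The two facts below are standard (see \cite{CS,LSV}). We include the
short proofs in our notation.

\subsection{Local splitting}
For a monic irreducible $p\in k[t]$ let $\calO_p$ be the completion of
$k[t]$ at $p$.

\begin{lem}\label{l:split}
If $p\neq t$, the action of $K[t]$ on $K\otimes_k\calO_p$ extends to
an action of $R$ which induces an isomorphism
\[
R\otimes_{k[t]}\calO_p\cong\mathrm{End}_{\calO_p}(K\otimes_k\calO_p).
\]
For $p=t-1$ the action can be chosen to reduce modulo $p$ to the
action of $R$ on $K$.
\end{lem}
\begin{proof}
The algebra $K\otimes_k\calO_p$ is a product of unramified extensions
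of $\calO_p$, so every unit of $\calO_p$ is a norm from it. Choose
$\theta$ with $\theta\sigma(\theta)\cdots\sigma^{d-1}(\theta)=t$. If
$p=t-1$, Hensel's lemma allows us to take $\theta\equiv1$. Let $\tau$
act by $v\mapsto\theta\sigma(v)$. By the linear independence of
automorphisms, $1,\sigma,\ldots,\sigma^{d-1}$ is a basis of
$\mathrm{End}_k(K)$ over $K$. It is therefore also a basis of
$\mathrm{End}_{\calO_p}(K\otimes_k\calO_p)$ over $K\otimes_k\calO_p$.
Since $\tau^i$ acts as a unit times $\sigma^i$, the lemma follows.
\end{proof}

\subsection{The stabilizer of a vertex}
\begin{lem}\label{l:free}
The stabilizer in $\G$ of the class of $\Lambda_0$ is trivial.
\end{lem}
\begin{proof}
By \eqref{e:u}, the inverse of $s_z$ in $\G$ is represented by
$zuz^{-1}$. So any $\gamma\in\G$ is represented by some $x\in R$ with
constant term $1$, such that $xy=(1-t)^l$ for some $y\in R$ and
$l\geq0$. After dividing by a power of $1-t$ we may assume that
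$x\notin(1-t)R$. If $\gamma$ fixes the class of $\Lambda_0$, then $x$
is invertible modulo $1-t$. This forces $y\in(1-t)^lR$, so $x$ is a
unit of $R$. Having constant term $1$, it is equal to $1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Anderson} G.~W. Anderson, \emph{The evaluation of Selberg
sums}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{311} (1990),
469--472.

\bibitem{BC} C.~Bordenave and B.~Collins, \emph{Eigenvalues of random
lifts and polynomials of random permutation matrices}, Ann. of Math.
\textbf{190} (2019), 811--875.

\bibitem{CS} D.~I. Cartwright and T.~Steger, \emph{A family of
$\tilde A_n$-groups}, Israel J. Math. \textbf{103} (1998), 125--140.

\bibitem{CGTV} C.-F. Chen, J.~Garza-Vargas, J.~A. Tropp and R.~van
Handel, \emph{A new approach to strong convergence}, arXiv:2405.16026.

\bibitem{Friedman} J.~Friedman, \emph{A proof of Alon's second
eigenvalue conjecture and related problems}, Mem. Amer. Math. Soc.
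\textbf{195} (2008), no.~910.

\bibitem{Haagerup} U.~Haagerup, \emph{An example of a non nuclear
$C^*$-algebra, which has the metric approximation property}, Invent.
Math. \textbf{50} (1979), 279--293.

\bibitem{HT} U.~Haagerup and S.~Thorbj\o rnsen, \emph{A new
application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$
is not a group}, Ann. of Math. \textbf{162} (2005), 711--775.

\bibitem{vanHandel} R.~van Handel, \emph{The strong convergence
phenomenon}, arXiv:2507.00346.

\bibitem{HM} W.~Hide and M.~Magee, \emph{Near optimal spectral gaps
for hyperbolic surfaces}, Ann. of Math. \textbf{198} (2023), 791--824.

\bibitem{KP} D.~A. Kazhdan and S.~J. Patterson, \emph{Metaplectic
forms}, Publ. Math. IH\'ES \textbf{59} (1984), 35--142.

\bibitem{Kubota} T.~Kubota, \emph{On automorphic functions and the
reciprocity law in a number field}, Kinokuniya, Tokyo, 1969.

\bibitem{LLP} E.~Lubetzky, A.~Lubotzky and O.~Parzanchevski,
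\emph{Random walks on Ramanujan complexes and digraphs}, J. Eur. Math.
Soc. \textbf{22} (2020), 3441--3466.

\bibitem{LPS86} A.~Lubotzky, R.~Phillips and P.~Sarnak, \emph{Hecke
operators and distributing points on the sphere I}, Comm. Pure Appl.
Math. \textbf{39} (1986), S149--S186.

\bibitem{LPS} A.~Lubotzky, R.~Phillips and P.~Sarnak, \emph{Ramanujan
graphs}, Combinatorica \textbf{8} (1988), 261--277.

\bibitem{LSV} A.~Lubotzky, B.~Samuels and U.~Vishne, \emph{Explicit
constructions of Ramanujan complexes of type $\tilde A_d$}, European
J. Combin. \textbf{26} (2005), 965--993.

\bibitem{Magee} M.~Magee, \emph{Strong convergence of unitary and
permutation representations of groups}, arXiv:2503.21619.

\bibitem{MS} M.~Magee and M.~de la Salle, \emph{$\SL_4(\mathbf Z)$ is
not purely matricial field}, C. R. Math. Acad. Sci. Paris \textbf{362}
(2024), 903--910.

\bibitem{Margulis} G.~A. Margulis, \emph{Explicit group-theoretic
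constructions of combinatorial schemes and their applications in the
construction of expanders and concentrators}, Problems Inform.
Transmission \textbf{24} (1988), 39--46.

\bibitem{Morgenstern} M.~Morgenstern, \emph{Existence and explicit
constructions of $q+1$ regular Ramanujan graphs for every prime power
$q$}, J. Combin. Theory Ser. B \textbf{62} (1994), 44--62.

\bibitem{OW} R.~O'Donnell and X.~Wu, \emph{Explicit near-fully
X-Ramanujan graphs}, Proc. 61st IEEE Symposium on Foundations of
Computer Science (2020), 1045--1056.

\bibitem{Voiculescu} D.~Voiculescu, \emph{Around quasidiagonal
operators}, Integral Equations Operator Theory \textbf{17} (1993),
137--149.
\end{thebibliography}

\end{document}
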